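# Wirsing's problem in large degree for real and complex numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, outside a set of Hausdorff dimension zero, every real number is approximable by algebraic integers of degree $n$ with exponent $(1-o(1))n$, and every non-real number with exponent $(\frac12-o(1))n$. Away from a zero-dimensional set, this establishes the asymptotic form of Wirsing's conjecture and gives the expected asymptotics of the uniform exponents of Davenport and Schmidt. The proof applies Roth's method to lattices of polynomials of several degrees at once, with a counting argument in place of Roth's lemma.

## 1. Introduction

The classifications of Mahler and Koksma measure, in two different ways, how close a transcendental number comes to being algebraic. Let $H(P)$ be the largest absolute value of the coefficients of a polynomial $P$. For an algebraic number $\alpha$, let $H(\alpha)=H(P)$, where $P$ is its minimal polynomial over $\mathbb Z$. For $z\in\mathbb C$, Mahler's exponent $w_n(z)$ and Koksma's exponent $w_n^*(z)$ are the suprema of those $w$ for which
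$$0<|P(z)|\le H(P)^{-w},\qquad\text{respectively}\qquad 0<|z-\alpha|\le H(\alpha)^{-w-1},$$
has infinitely many solutions $P\in\mathbb Z[x]$, respectively $\alpha\in\overline{\mathbb Q}$, of degree at most $n$. Throughout the paper we put
$$d=d(z)=1\ \text{ if } z\in\mathbb R,\qquad d=d(z)=2\ \text{ if } z\notin\mathbb R .$$

By Dirichlet's Principle, $w_n(z)\ge\frac{n+1}d-1$ for every transcendental $z$. Sprindžuk [Sp] proved that both exponents equal $\frac{n+1}d-1$ for almost all real and almost all complex $z$. His theorem on $w_n$ was extended to real analytic manifolds by Kleinbock and Margulis [KM], and to complex analytic manifolds by Kleinbock [K].

No analogue of Dirichlet's Principle is known for $w_n^*$. In 1961 Wirsing [W] asked whether $w_n^*(z)\ge n$ for every transcendental real $z$. He proved the lower bound $\frac{n+1}2$ for real $z$, and $\frac n4$ for non-real $z$. Davenport and Schmidt [DS1] gave a positive answer for $n=2$. For large $n$ the factor $\frac12$ stood for sixty years. It was raised to $0.577\ldots$ by Badziahin and Schleischitz [BS], and then to $0.765\ldots$ by Poëls [P1].

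Less is known about two related problems from [DS2]. The first is approximation to real numbers by algebraic *integers* of degree $n$, where Poëls and Roy [PR] obtained the exponent $\frac n2+c\sqrt n$. The second concerns the uniform exponents $\hat w_n(z)$ and, for real $z$, $\hat\lambda_n(z)$. These are the suprema of those $w$ and $\lambda$ for which the systems
$$H(P)\le X,\quad |P(z)|\le X^{-w}\qquad\text{and}\qquad 0<y_0\le X,\quad \max_{1\le i\le n}|y_0z^i-y_i|\le X^{-\lambda}$$
are solvable for all large $X$, in nonzero $P\in\mathbb Z[x]$ of degree at most $n$ and in integers $y_i$ respectively. For transcendental real $z$, the known upper bounds [P2, PR] are asymptotically twice the generic values $n$ and $1/n$.

We show that in all these problems the generic behaviour is asymptotically correct, apart from a set of dimension zero.

**Theorem 1.1.** *There is a set $E\subset\mathbb C$ of Hausdorff dimension zero such that every $z\in\mathbb C\smallsetminus E$ has the following properties.*

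(a) *For every $\varepsilon>0$ and all sufficiently large $n$ there are infinitely many algebraic integers $\alpha$ of degree exactly $n$, real if $z$ is real, with*
$$0<|z-\alpha|\le H(\alpha)^{-(1-\varepsilon)n/d}.$$
*In particular, $\liminf_{n\to\infty}w_n^*(z)/n\ge 1/d$.*

(b) $\lim_{n\to\infty}\hat w_n(z)/n=1/d$. *If $z$ is real, then also $\lim_{n\to\infty}n\hat\lambda_n(z)=1$.*

*Remark 1.2.* By Sprindžuk's theorem, the constant $1/d$ in (a) cannot be increased.

*Remark 1.3.* The conclusions hold almost everywhere for every measure $\nu$ on $\mathbb C$ satisfying $\nu(B(z,r))\ll r^s$ for some $s>0$. No smoothness, doubling or non-degeneracy condition is needed. The statement has the same shape as the theorem of Einsiedler, Katok and Lindenstrauss [EKL] on Littlewood's conjecture, although the proofs are unrelated.

*Remark 1.4.* The theorem does not settle Wirsing's question in any fixed degree, and it does not say whether a given number belongs to $E$. In fixed degree, exceptions to the expected exponents do occur for algebraic integers and for uniform approximation, as Roy [R] discovered.

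In §2 we reduce the theorem to a statement about the first minima of lattices of polynomials. That statement is proved by contradiction, using an auxiliary polynomial in many groups of variables in the tradition of Roth and Schmidt (see [Sc, FW]). There are two new points. First, the target $z$ is transcendental, so the auxiliary polynomial has to work for all targets simultaneously. We pay for this by using many different degrees. Second, Roth's lemma is not available. Instead, we show in §§3–4 that the short vectors attached to a set of positive dimension move in algebraic families of large dimension. In §5 this turns the required non-vanishing into a dimension count.

## 2. Lattices and successive minima

Let $\mathcal P_N(\mathbb K)$ be the set of polynomials of degree less than $N$ with coefficients in $\mathbb K$. We will often use Gelfond's lemma: $H(PQ)\asymp H(P)H(Q)$ for polynomials of bounded degree. For $z\in\mathbb C$ and $t\ge0$ put
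$$\|P\|_{z,t}=\max\big(H(P),\,e^t|P(z)|\big).$$
Let $L_1(z,N,t)\le\dots\le L_N(z,N,t)$ be the logarithms of the successive minima of $\mathcal P_N(\mathbb Z)$ for this norm. This is the setting of parametric geometry of numbers [SS]. Up to a homothety it is also the trajectory of lattices used in [K], for the curve $(z,\dots,z^{N-1})$ and equal weights. The $L_a$ are nonnegative, and for $N\ge2$ Minkowski's second theorem gives
$$L_1+\dots+L_N=dt+O(1).\tag{2.1}$$
The error term is uniform for $z$ in a compact subset of $\mathbb R$ or of $\mathbb C\smallsetminus\mathbb R$. Note also that
$$\|xP\|_{z,t}\le\|P\|_{z,t}\qquad\text{if } |z|\le1.\tag{2.2}$$
We write $\Pi_z$ for the monic minimal polynomial of $z$ over $\mathbb R$. It has degree $d$.

Call $z$ *balanced* if, for every $\varepsilon>0$ and all sufficiently large $N$, there is an unbounded set of $t$ with
$$|L_a(z,N,t)-dt/N|\le\varepsilon t/N,\qquad a=1,\dots,N.\tag{2.3}$$
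Reversing the coefficients of polynomials shows that $z\neq0$ is balanced if and only if $1/z$ is.

**Lemma 2.1.** *A balanced transcendental number satisfies* (a) *and* (b) *of Theorem 1.1.*

*Proof.* For (a) we use the construction of [DS2, BT]. Take $t$ as in (2.3). There are linearly independent $P_1,\dots,P_N\in\mathcal P_N(\mathbb Z)$ with $\|P_a\|_{z,t}\le B:=e^{(d+\varepsilon)t/N}$. For a large constant $C$ put $Q_0=\Pi_z\cdot(x^{N-d}+CB)$, and write $Q_0=x^N+2+4\sum c_aP_a$ with $c_a\in\mathbb R$. The polynomial
$$Q=x^N+2+4\textstyle\sum\lfloor c_a\rfloor P_a$$
is irreducible by Eisenstein's criterion, and $\|Q-Q_0\|_{z,t}\le4NB$. If $C$ is large enough in terms of $z$ and $N$, then
$$H(Q)\ll B,\qquad |Q(z)|\ll Be^{-t},\qquad |Q'(z)|\ge B.$$
So $Q$ has a root $\alpha$ with $|z-\alpha|\ll e^{-t}\ll H(\alpha)^{-N/(d+\varepsilon)}$. For real $z$ and large $t$, the intermediate value theorem provides a real such root. Letting $t\to\infty$ gives (a), since $\varepsilon$ is arbitrary.

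For (b), the lower bounds come from Dirichlet's Principle. Let $N=n+1$. If $0<w<\hat w_n(z)$, the choice $e^t=X^{w+1}$ gives $L_1\le t/(w+1)$ for all large $t$. If $0<\lambda<\hat\lambda_n(z)$, take $e^t=X^{1+\lambda}$. The nonzero integral linear form $\varphi$ with $\varphi(x^i)=y_i$ satisfies $|\varphi(P)|\ll X^{-\lambda}\|P\|_{z,t}$. Hence $L_N\ge\lambda t/(1+\lambda)-O(1)$ for all large $t$. Comparing these two estimates with (2.3) gives the upper bounds. ∎

For $A\ge4$, let $S_A$ be the set of $z$ such that, for every $k\ge1$,
$$|P(z)|\gg_{z,k}H(P)^{-Ak}\qquad\text{for all nonzero }P\in\mathbb Z[x]\text{ with }\deg P\le k.\tag{2.4}$$
This is a Borel set of transcendental numbers.

**Lemma 2.2.** $\dim(\mathbb C\smallsetminus S_A)\le4/A$.

*Proof.* Let $s=4/A$. There are $O(H^{k+1})$ algebraic numbers of degree at most $k$ and height at most $H$. So the set where $w_k^*+1>(k+1)/s$ for some $k$ has dimension at most $s$. At any other transcendental point, the classical inequality $w_k\le w_k^*+k-1$ (see [W, B]) gives $w_k\le3k/s<Ak$. ∎

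Next we reduce (2.3) to a lower bound for $L_1$. Let $X(n,\varepsilon)$ be the set of $z$ with $|z|\le1$ such that, for all sufficiently large $t$,
$$L_1(z,k,t)\le(1-\varepsilon)dt/k\qquad\text{for some integer }k\in[n,2n].\tag{2.5}$$
It is a countable union of compact sets.

**Lemma 2.3.** *Let $z\in S_A$ and $|z|\le1$. Suppose that for every $\varepsilon>0$ the point $z$ lies in only finitely many of the sets $X(n,\varepsilon)$. Then $z$ is balanced.*

*Proof.* We adapt the linear recurrence argument of [DS2]. Fix $0<\beta\le1/(10A)$ and a large $N$, and put $J=\lfloor\beta N\rfloor$, $k=N-J$. Since $z\notin X(k,\beta^2/2)$, there is an unbounded set of $t$ with
$$L_1(z,k,t)>(1-\beta^2/2)dt/k,\qquad L_1(z,N,t)>(1-\beta^2/2)dt/N.$$
As $\beta$ is arbitrarily small, it suffices to show that $L_N(z,N,t)\le(1+\beta)dt/k+\log N!$ for all large $t$ in this set.

Suppose that this fails for arbitrarily large such $t$, and put $\rho=N!\,e^{-L_N(z,N,t)}$. Then $\rho<e^{-(1+\beta)dt/k}$. By Mahler's theorem on polar bodies, there is a nonzero integral linear form $\varphi$ on $\mathcal P_N(\mathbb R)$ with $|\varphi(P)|\le\rho\|P\|_{z,t}$. By the Hahn–Banach theorem,
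$$\varphi(P)=\operatorname{Re}\big(cP(z)\big)+O\big(\rho H(P)\big)\tag{2.6}$$
for some $c$, which is real if $z$ is. Since $\varphi$ is integral and nonzero, $|c|\gg1$.

Let $S\subset\mathcal P_k(\mathbb R)$ be spanned by the integer polynomials of norm at most $e^{(1+\beta)dt/k}$. By (2.1) and the lower bound for $L_1(z,k,t)$, its codimension is at most $\beta k/2+o(1)<J$. By (2.2) and integrality, the forms $\varphi_i(P)=\varphi(x^iP)$, $0\le i\le J$, on $\mathcal P_k(\mathbb R)$ all vanish on $S$. So there is a least $g\le J$ for which $\varphi_0,\dots,\varphi_g$ are linearly dependent. The relation among them gives a primitive $G\in\mathbb Z[x]$ of degree $g$ with $\varphi(G\mathcal P_k)=0$. Applying (2.6) to $G$ and $xG$, we get
$$|cG(z)|\ll\rho H(G).$$
In particular $g\ge1$.

The independent integral forms $\varphi_0,\dots,\varphi_{g-1}$ vanish on $G\mathcal P_{k-g}(\mathbb Z)$. This lattice has corank $g$ in $\mathcal P_k(\mathbb Z)$ and is primitive by Gauss's lemma. By homogeneity and compactness, its covolume is $\gg H(G)^{k-g}$. By (2.6), the $\varphi_i$ have norm $O(|c|)$ and lie within $O(1)$ of a fixed $d$-dimensional space. Hence
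$$H(G)^{k-g}\ll\|\varphi_0\wedge\dots\wedge\varphi_{g-1}\|\ll|c|^d .$$
It follows that $|G(z)|\ll\rho H(G)^{1-(k-g)/d}\le\rho H(G)^{-Ag}$. Since $\rho\to0$, this contradicts (2.4). ∎

Here is the main estimate of the paper.

**Theorem 2.4.** *For any $\varepsilon,s\in(0,1)$ there exist $K\in\mathbb N$ and $C\ge2$ with the following property. If $n_1\ge C$ and $n_{j+1}\ge Cn_j^2$ for $1\le j<K$, then*
$$\dim\bigcap_{j=1}^KX(n_j,\varepsilon)\le s.$$

*Proof of Theorem 1.1 assuming Theorem 2.4.* Fix $\varepsilon$. For every $s$, the set of points lying in infinitely many $X(n,\varepsilon)$ is covered by countably many intersections as above. So it has dimension zero. Let $E_0$ be the union of these sets over rational $\varepsilon\in(0,1)$, together with $\mathbb C\smallsetminus\bigcup_AS_A$. By Lemma 2.2, $\dim E_0=0$. By Lemmas 2.3 and 2.1 we can take $E=E_0\cup\{z: 1/z\in E_0\}$. ∎

## 3. Short subspaces and measure estimates

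From now on we fix $\varepsilon,s\in(0,1)$, and put $\delta=\varepsilon/20$ and $A=4/s$. Let $Z$ be a compact subset of the closed unit disc and $\nu$ a probability measure on $Z$. We assume that

- $Z$ is either contained in $\mathbb R$ or disjoint from it;
- $\nu(B(z,r))\ll r^s$ for all $z$ and $r$;
- for each $k$, (2.4) holds uniformly in $z\in Z$.

Such a pair $(Z,\nu)$ will be called *admissible*.

The constants $c_1,C_1$ below depend only on $\varepsilon$ and $s$. It is essential that they do not depend on $N$. Implied constants, and the meaning of "large $t$", may also depend on $(Z,\nu)$ and $N$. In this section $N$ is large in terms of $\varepsilon$, and $J=\lfloor\delta N\rfloor\ge\delta N/2$.

For a space $\Gamma$ of polynomials put $\Gamma^{(j)}=\Gamma+x\Gamma+\dots+x^j\Gamma$. Such spaces also play a central role in [P1, P2]. Call a nonzero subspace $\Gamma\subset\mathcal P_N(\mathbb Q)$ *$(z,t)$-short* if it is spanned by integer polynomials satisfying
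$$\|P\|_{z,t}\le e^{(1-17\delta)dt/N}.\tag{3.1}$$
For $z\in Z$, (2.2) shows that every $\Gamma^{(j)}$ is then also spanned by integer polynomials satisfying (3.1). All of these have height at most $e^{2t/N}$.

Our aim is to show that a short subspace, even when known only modulo a suitable prime, confines $z$ to a set of very small measure.

**Lemma 3.1.** *If $z\in Z$ and $\Gamma$ is $(z,t)$-short, then $|Q(z)|\ll e^{-14\delta t}H(Q)$ for all $Q\in\Gamma^{(2J)}$.*

*Proof.* Let $\mathbf w$ be the exterior product of a basis of $W=\Gamma^{(2J+1)}$ consisting of integer polynomials that satisfy (3.1). Its Euclidean norm is at least $1$. Let $\omega$ be the linear form $P\mapsto P(z)$ if $d=1$, and the exterior product of the real and imaginary parts of this form if $d=2$.

Since $\dim W\le(1+3\delta)N$, expanding the contraction of $\mathbf w$ with $\omega$ shows that its norm is
$$\ll e^{(1+3\delta)(1-17\delta)dt-dt}\le e^{-14\delta dt}.$$
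Computed in an orthonormal basis of $\mathbb RW$, the same norm equals $\|\mathbf w\|\cdot\|\omega|_{\mathbb RW}\|$. This proves the lemma for $d=1$. For $d=2$, use $|\omega(Q,xQ)|=|Q(z)|^2\,|\operatorname{Im}z|$. ∎

**Lemma 3.2.** *There is $c_1\in(0,1)$ such that, for large $t$ and any nonzero $P\in\mathcal P_N(\mathbb Z)$ with $H(P)\le e^{2t/N}$,*
$$\nu\{z:\ |P(z)|\le e^{-\delta t}\}\le e^{-c_1t}.$$

*Proof.* Let $z\in Z$ satisfy $|P(z)|\le e^{-\delta t}$. For a nonconstant irreducible factor $R$ of $P$, write $k=\deg R$ and $h=\log H(R)$. By Gelfond's lemma, the numbers $h$, counted with multiplicity, add up to at most $3t/N$. So the numbers $kt/N+Nh$ add up to at most $4t$, and some factor satisfies
$$-\log|R(z)|\ge\tfrac\delta4\,(kt/N+Nh).$$
By (2.4) the left side is at most $Akh+O(1)$. For large $t$ this forces $Ak\ge\delta N/4$. Therefore $|R(z)|\le e^{-bt}$, where $b=\delta^2/(16A)$.

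Order the roots $\alpha_1,\dots,\alpha_k$ of $R$ by increasing distance from $z$, and put $\rho_j=\max(0,-\log|z-\alpha_j|)$. Then $\sum\rho_j\ge bt$. For $i<j$ we have $|\alpha_i-\alpha_j|\le2|z-\alpha_j|\le4e^{-\rho_j}\max(1,|\alpha_j|)$. Since the Mahler measure of $R$ is $O(H(R))$, this gives
$$1\le|\operatorname{disc}R|\ll H(R)^{2k-2}\,e^{-2\sum(j-1)\rho_j}.$$
Hence $\sum(j-1)\rho_j\le4t$. With $B=\lceil8/b\rceil$ we get $\sum_{j>B}\rho_j\le bt/2$, and so $\rho_1\ge bt/(2B)$.

Thus $z$ lies within $e^{-bt/(2B)}$ of one of the roots of $P$, and we can take $c_1=sb/(3B)$. ∎

The *reduction modulo $p$* of a rational subspace is the image of its integer points modulo $p$. It has the same dimension as the subspace. The use of congruences in the next lemma is borrowed from the $p$-adic determinant method [HB]. Put $C_1=80A/\delta^2$.

**Lemma 3.3.** *Let $t$ be large and let $p\ge e^{C_1t/N}$ be a prime. Suppose that to each $z$ in a Borel set $Z'\subset Z$ there is attached a $(z,t)$-short subspace $\Gamma_z\subset\mathcal P_N(\mathbb Q)$, and that all the spaces $\Gamma_z^{(J)}$ have the same reduction modulo $p$. Then $\nu(Z')\le e^{-c_1t}$.*

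*Proof.* Fix $z'\in Z'$ and a nonzero integer polynomial $P\in\Gamma_{z'}$ with $H(P)\le e^{2t/N}$. By Lemma 3.2, it suffices to prove that $|P(z)|\le e^{-\delta t}$ for every $z\in Z'$.

Let $W=\Gamma_z^{(J)}$ and $W'=\Gamma_{z'}^{(J)}$. Write $r=\dim W$ and $r+q=\dim(W+W')\le2N$. Choose a basis $Q_1,\dots,Q_r$ of $W$ and complete it to a basis of $W+W'$ by elements of $W'$, using only integer polynomials of height at most $e^{2t/N}$. The resulting matrix has rank at most $r$ modulo $p$. So a nonzero maximal minor is divisible by $p^q$, while its size is $O(e^{4t})$. Therefore
$$q\le5N/C_1\le J/2.$$

Consider $S=\{U\in\mathcal P_{J+1}(\mathbb Q): UP\in W\}$. Since $UP\in W'$ for every $U\in\mathcal P_{J+1}(\mathbb Q)$, the codimension of $S$ is at most $q$. The linear system $UP=\sum a_iQ_i$ has $J+1+r$ unknowns and rank at most $r+q$. By Siegel's lemma, $S$ contains a nonzero integer polynomial $U$ with
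$$H(U)\ll\big(e^{2t/N}\big)^{(r+q)/(J+1-q)}\le e^{8t/J}.$$

Let $G$ be the primitive greatest common divisor of the elements of $S$. Then $\deg G\le q$ by the bound on the codimension, and $H(G)\ll e^{8t/J}$ because $G$ divides $U$. Since $\mathbb Q$ is infinite, $G$ is already the greatest common divisor of two elements $U_1,U_2\in S$. Write $G=V_1U_1+V_2U_2$ with $V_1,V_2\in\mathcal P_{J+1}(\mathbb Q)$. Then $GP\in\Gamma_z^{(2J)}$. Lemma 3.1 and (2.4) now give
$$|P(z)|\ll e^{-14\delta t}H(P)\,H(G)^{Aq+1}\ll\exp\Big(-14\delta t+\frac{2t}N+\frac{8t}J+\frac{8Aqt}J\Big).$$
We have $8Aq/J\le\delta$ by the choice of $C_1$, and $2/N+8/J\le\delta$ since $N$ is large. Thus $|P(z)|\le e^{-\delta t}$. ∎

**Corollary 3.4.** *Let $t$ be large, and let a $(z,t)$-short subspace $\Gamma_z$ be given for each $z$ in a Borel set $Z'\subset Z$. Suppose that the spaces $\Gamma_z^{(J)}$ have the same dimension, and that their Plücker points lie on a projective variety over $\mathbb Q$ of pure dimension $f$ and degree $\Delta$. Then*
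$$\nu(Z')\ll\Delta\exp\big((C_1f/N-c_1)t\big).$$

*Proof.* Take a prime $p$ with $e^{C_1t/N}\le p\ll e^{C_1t/N}$. The closure of the variety in projective space over $\mathbb Z$ is flat. So its fibre at $p$ also has pure dimension $f$ and degree $\Delta$, and therefore has at most $\Delta(p^f+\dots+p+1)$ points over $\mathbb F_p$. Apply Lemma 3.3 to each of these points. ∎

## 4. Algebraic families and tangent vectors

We begin the proof of Theorem 2.4 by fixing the constants. Choose an integer $\Lambda\ge8/c_1$, and put
$$\theta=\frac{c_1\delta^2}{256\,C_1},\qquad\gamma=\frac{\delta}{\lceil2/\theta\rceil},\qquad\kappa=\frac{\theta\gamma}2,\qquad\eta=\frac\kappa{16},\qquad K=\Big\lceil\frac{384(2\log\Lambda+1)}{\kappa^2}\Big\rceil .$$
Choose $C\ge\max(2/\delta,\ 24/\kappa,\ 72C_1/c_1)$ so large that §3 applies to every $N\ge C$. All these numbers depend only on $\varepsilon$ and $s$. Given $n_1,\dots,n_K$ as in the theorem, fix $M\in\mathbb N$ with
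$$(4n_KKM)^2e^{-M}<\kappa/8.\tag{4.1}$$

Suppose that $\bigcap_jX(n_j,\varepsilon)$ has dimension greater than $s$. By Lemma 2.2, so does its intersection with $S_A$. Apply Frostman's lemma, and then pass to a compact subset of positive measure on which the constants in (2.4) and the thresholds in (2.5) are uniform. We obtain an admissible pair $(Z,\nu)$ and a number $t_0$ such that (2.5) holds for all $z\in Z$, all $t\ge t_0$ and all $n\in\{n_1,\dots,n_K\}$. We will derive a contradiction.

**Lemma 4.1.** *For $z,t,n$ as above, let $r(N,\tau)$ be the number of indices $a$ with $L_a(z,N,t)\le\tau$. There exist $N\in[n,3n]$ and $\tau\le(1-18\delta)dt/N$ such that $r=r(N,\tau)$ satisfies*
$$r\ge1,\qquad r(N+1,\tau)\le r+8/\delta,\qquad r(N,\tau+\gamma t/N)\le r+\theta N.$$

*Proof.* Take $k$ from (2.5), and put $u=\lfloor\delta k\rfloor$, $v=\lceil2/\theta\rceil$ and $\tau_j=(1-\varepsilon+j\delta/v)dt/k$. Consider the pairs $(N,\tau_j)$ with $k\le N<k+u$ and $0\le j<v$. All of them satisfy $r\ge1$ and the required bounds on $N$ and $\tau$. Also $\tau_{j+1}-\tau_j\ge\gamma t/N$.

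The function $r(N,\tau)$ is nondecreasing in both variables and is at most $N$. By telescoping, the average of $r(N+1,\tau_j)-r(N,\tau_j)$ over these pairs is at most $2k/u\le4/\delta$. Similarly, the average of $\big(r(N,\tau_{j+1})-r(N,\tau_j)\big)/N$ is at most $\theta/2$. So each of the last two required inequalities fails for fewer than half of the pairs. ∎

We will use $K$ degrees at each of $M$ times. Let $m=KM$, and identify the pairs $(l,j)$, $1\le l\le M$, $1\le j\le K$, in lexicographic order, with the indices $i=1,\dots,m$. For a large integer $T$ and $i=(l,j)$, put $t_i=\Lambda^lT$. From now on, implied constants may depend on everything except $T$ and $z$.

For each $l$, divide $Z$ into $O(e^{2\Lambda^lT})$ Borel cells of diameter at most $e^{-\Lambda^lT}$, and pick a point in each cell. Let $z\in Z$ and $i=(l,j)$, and let $z'$ be the chosen point of the $l$-th level cell containing $z$. Apply Lemma 4.1 to $z',t_i,n_j$, and define:

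- $N_i=N$, $\ r_i=r(N,\tau)$ and $r_i'=r(N,\tau+\gamma t_i/N)$;
- linearly independent $b_{i,1},\dots,b_{i,N_i}\in\mathcal P_{N_i}(\mathbb Z)$ realizing the successive minima of $\|\cdot\|_{z',t_i}$;
- $\mu_{i,a}$, the least integer multiple of $\eta$ that is at least $N_iL_a(z',N_i,t_i)/t_i$.

All choices are made once for each cell. The norms $\|\cdot\|_{z,t_i}$ and $\|\cdot\|_{z',t_i}$ differ by a bounded factor. Together with (2.1), this gives, for large $T$,
$$\|b_{i,a}\|_{z,t_i}\ll e^{\mu_{i,a}t_i/N_i},\qquad \frac1{N_i}\sum_a\mu_{i,a}\le d+2\eta.\tag{4.2}$$
The $\mu_{i,a}$ are nonnegative and nondecreasing in $a$, and
$$\mu_{i,r_i}\le3,\qquad r_i'\le r_i+\theta N_i,\qquad \mu_{i,a}\ge\mu_{i,r_i}+\gamma/2\quad\text{for }a>r_i'.\tag{4.3}$$
Let $\Gamma_i$ and $\Gamma_i'$ be the spans of the first $r_i$ and the first $r_i'$ of the $b_{i,a}$. Then $\Gamma_i$ is $(z,t_i)$-short, and by (2.2) and Lemma 4.1,
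$$\dim(\Gamma_i+x\Gamma_i)\le r_i+8/\delta.\tag{4.4}$$

The numerical data $(N_i,r_i,r_i',\mu_{i,a})$ range over a finite set independent of $T$. Fix a value of these data such that the set $Z_T$ of points producing it satisfies $\limsup_T\nu(Z_T)>0$. For $z\in Z_T$, regard $\mathbf b(z,T)=(b_{i,a})$ as a rational point of $\prod_i\operatorname{GL}_{N_i}$.

Call a subset $Y$ of this variety *frequent* if
$$\limsup_{T\to\infty}\ \nu\{z\in Z_T:\ \mathbf b(z,T)\in Y\}>0 .$$
By the Noetherian property there is a minimal frequent Zariski closed subset $Y$ defined over $\mathbb Q$. By minimality, $Y$ is irreducible over $\mathbb Q$, and
$$\text{every nonempty Zariski open subset of }Y\text{ defined over }\mathbb Q\text{ is frequent.}\tag{4.5}$$
In particular, the points $\mathbf b(z,T)$ that lie on $Y$ are Zariski dense in it. Hence $Y$ is geometrically irreducible. We now regard $b_{i,a}$, $\Gamma_i$ and $\Gamma_i'$ as functions of $y\in Y(\mathbb C)$. The closed condition (4.4) holds on all of $Y$.

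The purpose of (4.4) is to provide a bounded number of generators, through the following form of Kronecker's normal form for pencils. A *chain* is a sequence $Q,xQ,\dots,x^\ell Q$ with $Q\ne0$.

**Lemma 4.2.** *Over any field, a finite-dimensional space $\Gamma$ of polynomials is spanned by $\rho=\dim(\Gamma+x\Gamma)-\dim\Gamma$ chains contained in $\Gamma$.*

*Proof.* We use induction on $\dim\Gamma$. If $\Gamma\ne0$, then $\rho\ge1$, and $\tilde\Gamma=\{Q\in\Gamma: xQ\in\Gamma\}$ has codimension $\rho$ in $\Gamma$. So $\tilde\Gamma$ is spanned by $\tilde\rho=\dim(\tilde\Gamma+x\tilde\Gamma)-\dim\tilde\Gamma$ chains. Extended by one term each, these chains span $\tilde\Gamma+x\tilde\Gamma$, which has codimension $\rho-\tilde\rho$ in $\Gamma$. Add $\rho-\tilde\rho$ chains of length one. ∎

At a smooth point $y\in Y(\mathbb C)$, let $\mathcal T_i(y)$ be the space of tangent vectors to $Y$ on which the differentials of all $b_{i',a}$ with $i'<i$ vanish.

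**Proposition 4.3.** *For each $i$ there is a rational map $v_i:Y\dashrightarrow\mathcal P_{N_i}$, depending only on $b_{i,1},\dots,b_{i,N_i}$, such that at a general point $y$:*

(i) *$v_i(y)$ is a nonzero element of $\Gamma_i(y)$;*

(ii) *the map $\mathcal T_i(y)\to\mathcal P_{N_i}(\mathbb C)/\Gamma_i'(y)$ induced by $dv_i$ has rank at least $\theta N_i$.*

*Proof.* Let $i=(l,j)$, $N=N_i$ and $J=\lfloor\delta N\rfloor$. On a dense open subset of $Y$, the formula $\psi(y)=\Gamma_i(y)^{(J)}$ defines a morphism to a Grassmannian. Let $\pi$ be the projection of $Y$ to the factors $(l',j')$ with $l'<l$.

Let $Y'$ and $Y''$ be the closures of the images of $(\pi,\psi)$ and $\pi$, and put $f=\dim Y'-\dim Y''$. Over a dense open subset of $Y''$, the fibres of $Y'\to Y''$ are projective varieties of pure dimension $f$ and bounded degree. The point $\pi(\mathbf b(z,T))$ depends only on the cells of levels $l'<l$ containing $z$, so it takes $O(e^{4t_i/\Lambda})$ values. Apply Corollary 3.4 to each value. For a suitable dense open subset $Y^\circ\subset Y$ defined over $\mathbb Q$, we get
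$$\nu\{z\in Z_T:\ \mathbf b(z,T)\in Y^\circ\}\ll\exp\big((4/\Lambda+C_1f/N-c_1)\,t_i\big).$$
By (4.5) the left side does not tend to zero. Since $4/\Lambda\le c_1/2$, we conclude that $f\ge c_1N/(2C_1)$.

By generic smoothness, $f$ is the rank of $d\psi$ on $\ker d\pi$ at a general point. The codimension of $\mathcal T_i(y)$ in $\ker d\pi$ is at most
$$\sum_{j'<j}(3n_{j'})^2\le18N/C\le c_1N/(4C_1).$$
Hence $d\psi$ has rank at least $c_1N/(4C_1)$ on $\mathcal T_i(y)$.

Now apply Lemma 4.2 to $\Gamma_i$ over the subfield of $\mathbb Q(Y)$ generated by the coefficients of $b_{i,1},\dots,b_{i,N}$. By (4.4) we get at most $8/\delta$ chains. From each chain $Q,\dots,x^\ell Q$ keep the last term and the terms $x^aQ$ with $J\mid a$. This leaves at most $(8/\delta)(2+N/J)\le32/\delta^2$ nonzero elements $v\in\Gamma_i$, and their multiples $x^av$, $0\le a\le J$, span $\Gamma_i^{(J)}$.

If a tangent vector $\xi$ at a general point satisfies $dv(\xi)\in\Gamma_i(y)$ for all these $v$, then $d(x^av)(\xi)\in\Gamma_i(y)^{(J)}$ for all $a\le J$, and so $d\psi(\xi)=0$. Therefore, for one of them, the map $\mathcal T_i(y)\to\mathcal P_N(\mathbb C)/\Gamma_i(y)$ induced by $dv$ has rank at least
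$$\frac{\delta^2}{32}\cdot\frac{c_1N}{4C_1}=2\theta N.$$
By (4.3), passing to the quotient by $\Gamma_i'(y)$ lowers the rank by at most $\theta N$. ∎

## 5. Auxiliary polynomials and non-vanishing

For $i=(l,j)$ put $D_i=N_i\Lambda^{M-l}$, so that
$$D_it_i/N_i=\Lambda^MT\qquad\text{for all }i.\tag{5.1}$$
Let $\mathcal R$ be the space of polynomial functions $F(P_1,\dots,P_m)$ on $\prod_i\mathcal P_{N_i}(\mathbb C)$ that are homogeneous of degree $D_i$ in $P_i$ for each $i$. This space does not depend on $T$. For $F\in\mathcal R$ write
$$F\Big(\sum_au_{1,a}b_{1,a},\ \dots,\ \sum_au_{m,a}b_{m,a}\Big)=\sum_\beta F_\beta(\mathbf b)\,u^\beta .$$
Give the variable $u_{i,a}$ the weight $\mu_{i,a}/D_i$. Call a monomial *light* if its weight is at most $(d-\kappa/2)m$. Let $\mathcal B\subset\mathcal R$ consist of those $F$ for which $F_\beta$ vanishes on $Y$ whenever $u^\beta$ is light. This subspace is defined over $\mathbb Q$.

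The next lemma takes the place of Roth's lemma.

**Lemma 5.1.** $\operatorname{codim}\mathcal B\ge\frac\kappa8\dim\mathcal R$.

*Proof.* Fix a general smooth point $y_0\in Y(\mathbb C)$, and put $e_i=\lceil\theta N_i\rceil$. By Proposition 4.3 there are $\xi_{i,1},\dots,\xi_{i,e_i}\in\mathcal T_i(y_0)$ such that the polynomials $f_{i,k}=dv_i(\xi_{i,k})$ are linearly independent modulo $\Gamma_i'(y_0)$.

We change the basis $\{b_{i,a}(y_0)\}$ of $\mathcal P_{N_i}(\mathbb C)$ as follows. Exchange one vector with $a\le r_i$ for $v_i(y_0)$, and exchange $e_i$ vectors with $a>r_i'$ for the $f_{i,k}$. Let $I_i$ be the set of indices $a$ that were kept. The coordinates along the kept vectors retain the weights $\mu_{i,a}/D_i$. The coordinates along all the new vectors receive the weight $\mu_{i,r_i}/D_i$. Let $\mathcal G\subset\mathcal R$ be spanned by the light monomials in these new coordinates.

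On average over the monomials of $\mathcal R$, each coordinate of the $i$-th group has exponent $D_i/N_i$. By (4.2) and (4.3), the average weight of a monomial is therefore at most
$$\sum_i\Big(d+2\eta+\frac3{N_i}-\frac{\theta\gamma}2\Big)\le\Big(d-\frac{3\kappa}4\Big)m.$$
Markov's inequality gives $\dim\mathcal G\ge\frac\kappa8\dim\mathcal R$. It remains to prove that $\mathcal G\cap\mathcal B=0$.

Choose a holomorphic map $\zeta=(\zeta_{i,k})\mapsto y(\zeta)\in Y(\mathbb C)$, defined near $0$, with $y(0)=y_0$ and $\partial y/\partial\zeta_{i,k}(0)=\xi_{i,k}$. Put $h_i=4m+2-2i$ and $\zeta_{i,k}=\sigma^{h_i}w_{i,k}$, where the $w_{i,k}$ are arbitrary complex numbers and $\sigma\to0$. Then
$$v_i(y(\zeta))=v_i(y_0)+\sigma^{h_i}\sum_kw_{i,k}f_{i,k}+O(\sigma^{h_i+2}).$$
Indeed, $dv_i(\xi_{i',k})=0$ for $i'>i$, we have $h_{i'}\ge h_i+2$ for $i'<i$, and all terms of second order are $O(\sigma^{4m+4})$.

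Introduce variables $u_{i,0}$ of weight $\mu_{i,r_i}/D_i$, and put
$$P_i=\sigma^{-h_i-1}u_{i,0}\,v_i(y(\zeta))+\sum_{a\in I_i}u_{i,a}\,b_{i,a}(y(\zeta)).$$
The new coordinates of $P_i$ are
$$\sigma^{-h_i-1}\big(u_{i,0}+O(\sigma)\big),\qquad\sigma^{-1}\big(u_{i,0}w_{i,k}+O(\sigma)\big),\qquad u_{i,a}+O(\sigma)\quad(a\in I_i).$$
So distinct monomials in the new coordinates have distinct monomials in $(u,w)$ as their leading coefficients in $\sigma$. This correspondence preserves weights if the $w_{i,k}$ are given weight zero.

Let $F\in\mathcal G$ be nonzero. For a suitable integer $h$, the polynomial $\sigma^hF(P_1,\dots,P_m)$ then tends to a nonzero polynomial in $(u,w)$ all of whose monomials are light. Consequently, for some $w$ and some small $\sigma\ne0$, a light monomial in $u$ occurs in $F(P_1,\dots,P_m)$.

On the other hand, $v_i(y(\zeta))$ lies in the span of the $b_{i,a}(y(\zeta))$ with $a\le r_i$. So when $P_i$ is written in the basis $\{b_{i,a}(y(\zeta))\}$, its $a$-th coordinate is a linear combination of variables of weight at least $\mu_{i,a}/D_i$. If $F$ belonged to $\mathcal B$, no light monomial in $u$ could then occur in $F(P_1,\dots,P_m)$. Hence $F\notin\mathcal B$. ∎

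We now impose vanishing conditions that work for all $z$ at once. Let $\Pi$ be a monic polynomial of degree $d$ with indeterminate coefficients, and substitute
$$P_i=R_i+\Pi Q_i,\qquad R_i\in\mathcal P_d,\quad Q_i\in\mathcal P_{N_i-d}.$$
Then $F$ becomes a polynomial in the coefficients of the $R_i$ and $Q_i$, homogeneous of degree $D_i$ in the $i$-th group. Its coefficients are polynomials of degree at most $D=\sum D_i$ in the $d$ unknown coefficients of $\Pi$.

If a monomial has degree $g_i$ in the coefficients of $R_i$, define its *order* to be $\sum_iN_ig_i/D_i$. Let $\mathcal A\subset\mathcal R$ consist of those $F$ in which every monomial of order less than $(d-\kappa/4)m$ has identically zero coefficient. This subspace is also defined over $\mathbb Q$.

**Lemma 5.2.** $\operatorname{codim}\mathcal A<\frac\kappa8\dim\mathcal R$.

*Proof.* There are $\dim\mathcal R$ monomials. Choose one uniformly at random. The exponent $\alpha$ of a given variable of the $i$-th group satisfies
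$$\mathbb E\,\alpha=\frac{D_i}{N_i},\qquad\mathbb E\,\alpha(\alpha-1)=\frac{2D_i(D_i-1)}{N_i(N_i+1)}.$$
Since $D_i\ge N_i$, this gives $\mathbb E\,\alpha^2\le3(D_i/N_i)^2$. So the independent nonnegative random variables $O_i=N_ig_i/D_i$ have mean $d$ and second moment at most $12$. It follows that $\mathbb E\,e^{-hO_i}\le e^{-hd+6h^2}$ for $h>0$.

Taking $h=\kappa/48$, we find that the order is less than $(d-\kappa/4)m$ with probability at most $e^{-\kappa^2m/384}$. By the choice of $K$, this is at most $\Lambda^{-2M}e^{-M}$. Each monomial of such order imposes at most $(D+1)^2\le(4n_KKM\Lambda^M)^2$ linear conditions on $F$. The lemma now follows from (4.1). ∎

*End of the proof of Theorem 2.4.* By Lemmas 5.1 and 5.2, there is $F\in\mathcal A\smallsetminus\mathcal B$ with integer coefficients. Fix a light monomial $u^\beta$ such that $F_\beta$ does not vanish identically on $Y$. By (4.5), for arbitrarily large $T$ there is $z\in Z_T$ for which $F_\beta(\mathbf b(z,T))$ is a nonzero integer.

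Divide each $b_{i,a}$ by $\Pi_z$ with remainder: $b_{i,a}=R_{i,a}+\Pi_zQ_{i,a}$. Then
$$H(R_{i,a})\ll|b_{i,a}(z)|\le e^{-t_i}\|b_{i,a}\|_{z,t_i},\qquad H(Q_{i,a})\ll\|b_{i,a}\|_{z,t_i}.$$
To compute $F_\beta(\mathbf b(z,T))$, substitute $\Pi=\Pi_z$, $R_i=\sum_au_{i,a}R_{i,a}$ and $Q_i=\sum_au_{i,a}Q_{i,a}$, and take the coefficient of $u^\beta$. A monomial of degree $g_i$ in the coefficients of each $R_i$ contributes
$$\ll\prod_{i,a}\|b_{i,a}\|_{z,t_i}^{\beta_{i,a}}\prod_ie^{-g_it_i}\ \ll\ \exp\Big(\Lambda^MT\Big(\sum_{i,a}\frac{\mu_{i,a}\beta_{i,a}}{D_i}-\sum_i\frac{N_ig_i}{D_i}\Big)\Big),$$
by (4.2) and (5.1). The first sum is at most $(d-\kappa/2)m$, because $u^\beta$ is light. The second is at least $(d-\kappa/4)m$ for every monomial that occurs, because $F\in\mathcal A$. Therefore
$$1\le|F_\beta(\mathbf b(z,T))|\ll e^{-\kappa m\Lambda^MT/4},$$
which is impossible for large $T$. This proves Theorem 2.4, and with it Theorem 1.1. ∎
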